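\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[First-order expansion for almost all eigenvalues]{First-order expansion for almost all Dirichlet eigenvalues of an elliptic system with oscillating coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

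\begin{document}

\begin{abstract}
We study the Dirichlet eigenvalues $\lambda^{\eps,k}$ of a symmetric elliptic system with bounded measurable $\eps$-periodic coefficients in $\Omega\subset\R^d$, $d\ge2$, when $k$ is of order $\eps^{-d}$. The wavelength is then comparable to the period. We prove a two-term Weyl law for the unsmoothed counting function, in $L^1$ norm with respect to the energy. It yields a first-order expansion of the individual eigenvalues, outside a set of indices of density zero. The result holds in Lipschitz domains whose normal is almost everywhere irrational, under a nonperiodicity condition on a diffractive billiard. For every choice of coefficients, we show that both conditions hold in almost every smooth domain. The main step is a reflection law for Bloch waves at a boundary which is incommensurate with the lattice.
\end{abstract}

\maketitle

\section{Introduction}

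We consider the eigenvalue problem
\begin{equation}\label{eig}
\left\{
\begin{array}{rll}
-\nabla\cdot A\bigl(\frac x\eps\bigr)\nabla v^\eps=&\lambda^\eps v^\eps,&x\in\Omega\\
v^\eps=&0,&x\in\partial\Omega
\end{array}\right.
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\R^d$, $d\geq2$. The unknown has $N\ge1$ components. The matrices $A^{\alpha\beta}(y)\in M_N(\R)$, $1\le\alpha,\beta\le d$, are only measurable in $y$, and repeated Greek indices are summed. Our standing assumptions are:
\begin{description}
\item[(A1) ellipticity] for some $c>0$ and all $\Xi\in(\R^N)^d$, $c|\Xi|^2\le A^{\alpha\beta}(y)\Xi^\beta\cdot\Xi^\alpha\le c^{-1}|\Xi|^2$;
\item[(A2) periodicity] $A(y+z)=A(y)$ for all $z\in\Z^d$;
\item[(A3) symmetry] $A^{\alpha\beta}_{ij}=A^{\beta\alpha}_{ji}$.
\end{description}
Let $\lambda^{\eps,1}\le\lambda^{\eps,2}\le\dots$ be the eigenvalues, and put
\[
\N^\eps(\mu):=\#\{k:\ \eps^2\lambda^{\eps,k}\le\mu\}.
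\]
We write $n(x)$ for the inward unit normal and $\sigma$ for the surface measure on $\partial\Omega$.

For $\xi\in\mathbb T^*:=\R^d/2\pi\Z^d$, let $E_1(\xi)\le E_2(\xi)\le\dots$ be the eigenvalues of the operator $H(\xi)$ defined by $-\nabla\cdot A\nabla$ on the functions with $\psi(y+z)=e^{i\xi\cdot z}\psi(y)$. The set of \emph{modes} $\B:=\{(\xi,E_j(\xi)):\xi\in\mathbb T^*,\ j\ge1\}$ carries the measure $m$ given by
\[
\int F\,dm:=(2\pi)^{-d}\sum_j\int_{\mathbb T^*}F(\xi,E_j(\xi))\,d\xi .
\]
The integrated density of states is $\rho(\mu):=m(\{E\le\mu\})$.

\subsection{What is the question?}
For a fixed index $k$, the first-order correction to $\lambda^{\eps,k}$ is governed by a boundary layer. Moskow and Vogelius \cite{MV} described it in convex polygons with rational slopes. Prange \cite{P}, building on the work of G\'erard-Varet and Masmoudi \cite{GM}, treated planar uniformly convex domains and Diophantine polygons. Zhuge \cite{Zh} extended the result for smooth convex domains to higher dimensions. As $k$ grows, the bound $|\lambda^{\eps,k}-\lambda^{0,k}|\le C\eps(\lambda^{0,k})^{3/2}$ of Kenig, Lin and Shen \cite{KLS} compares the eigenvalues with the homogenized ones. It ceases to be informative when $k$ is of order $\eps^{-d}$.

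In that range the homogenized operator is replaced by the Bloch spectrum. Allaire and Conca \cite{AC} showed that the limit points of $\eps^2\lambda^{\eps,k}$ make up the Bloch spectrum together with a boundary layer spectrum; see \cite{CD} for recent work. To leading order, $\N^\eps(\mu)\approx\eps^{-d}|\Omega|\rho(\mu)$. We ask for the next term, that is, for the behaviour of
\begin{equation}\label{defR}
R^\eps(\mu):=\eps^{d-1}\bigl(\N^\eps(\mu)-\eps^{-d}|\Omega|\rho(\mu)\bigr).
\end{equation}

For the Laplacian, the convergence of $R^\eps$ is Weyl's conjecture. Following Duistermaat and Guillemin \cite{DG}, Ivrii \cite{I} proved it in smooth domains whose periodic billiard trajectories form a null set. Petkov and Stojanov \cite{PS} showed that this condition is generic. No dynamical condition is needed once the counting function is smoothed: see Frank and Larson \cite{FL} for Riesz means of the Laplacian in Lipschitz domains, and Dietlein \cite{D} for traces of functions of ergodic operators in boxes. Smoothed formulas, however, do not locate individual eigenvalues. We are not aware of an earlier analogue of Ivrii's theorem for \eqref{eig}.

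\subsection{Difficulties and strategy}

\subsubsection{Reflection of Bloch waves}
A mode $\zeta=(\xi,E)$ is \emph{regular} if, near $\zeta$, the set $\B$ is the graph of an analytic function $E(\xi)$. Its velocity is then $v(\zeta):=\nabla E(\xi)$. Inside $\Omega$, a packet of Bloch waves travels with this velocity. At the boundary it meets a medium which is only quasiperiodic in the tangential directions, and the grating rule of physics allows infinitely many outgoing waves. This suggests the following \emph{diffractive billiard}.

A point $(x,\zeta)$, with $x\in\Omega$ and $\zeta$ regular, moves with velocity $v(\zeta)$ until it first meets $\partial\Omega$. If the normal $n$ exists there and $v(\zeta)\cdot n<0$, it may continue in any regular mode
\begin{equation}\label{grating}
\zeta'=(\xi+pn,E),\qquad p\in\R,\qquad v(\zeta')\cdot n>0.
\end{equation}
Otherwise it stops. We call \eqref{grating} a \emph{reflection with transfer $p$}. A point is \emph{periodic} if one of its trajectories comes back to it after a finite, nonzero number of reflections. When $n$ has rationally independent coordinates, the line $\xi+\R n$ is dense in $\mathbb T^*$. The branching is thus much wilder than in the branching billiards of Safarov and Vassiliev \cite{SV}.

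We never construct the reflected waves. Instead we use the fact that lattice translations which are almost tangent to the boundary almost commute with the evolution. This shows that most of the flux obeys \eqref{grating}, and does so with bounded transfers. The framework is that of Wigner measures for Bloch waves \cite{GMMP} and for boundary value problems \cite{GL}.

\subsubsection{From trajectories to eigenvalues}
We split the counting function according to the distance to the boundary. At macroscopic distance, the reflection law shows that waves do not return, and Wiener's Tauberian theorem applies. At distance $O(\eps)$, monotonicity in $\mu$ gives compactness. In between, we follow each packet in the time direction in which it stays longer in $\Omega$, an idea from the Seeley--Ivrii method \cite{Se,I}. The errors are summed by the Crofton--Santal\'o formula for chords.

\subsection{Outline of the results}
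We use two conditions on the domain:
\begin{description}
\item[(IRR) irrationality] $n(x)\notin\R\Z^d$ for $\sigma$-almost every $x\in\partial\Omega$;
\item[(NP) nonperiodicity] the periodic points form a null set for $dx\,dm$.
\end{description}

\begin{theo}\label{main}
Let $\Omega$ be a bounded Lipschitz domain satisfying {\bf(IRR)} and {\bf(NP)}. Then there is $S\in L^1_{loc}(\R)$ such that, for every $\Lambda>0$,
\[
\int_0^\Lambda\Bigl|\N^\eps(\mu)-\eps^{-d}|\Omega|\rho(\mu)-\eps^{1-d}S(\mu)\Bigr|\,d\mu=o(\eps^{1-d}).
\]
The function $S$ vanishes on $(-\infty,0)$ and is determined by
\begin{equation}\label{formS}
-\int g'(\mu)S(\mu)\,d\mu=\int_{\partial\Omega}s(g,n(x))\,d\sigma(x),\qquad g\in C_c^\infty(\R),
\end{equation}
where $s(g,n)$, defined in \eqref{defs}, depends only on $A$, $g$ and $n$.
\end{theo}

The absolute value stands inside the integral, so the theorem controls individual eigenvalues. For $\kappa>0$ let $\mu^0(\kappa):=\inf\{\mu:\rho(\mu)\ge\kappa\}$. Put $\mu^1(\kappa):=0$ if $\rho$ jumps at $\mu^0(\kappa)$, and otherwise
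\[
\mu^1(\kappa):=-\frac{S(\mu^0(\kappa))}{|\Omega|\,\rho'(\mu^0(\kappa))}.
\]

\begin{cor}\label{coreig}
Under the same assumptions, $\mu^1$ is defined almost everywhere. With $k=\lceil\kappa|\Omega|\eps^{-d}\rceil$,
\[
\eps^2\lambda^{\eps,k}=\mu^0(\kappa)+\eps\mu^1(\kappa)+\eps\,r^\eps(\kappa),
\]
where $r^\eps\to0$ in measure on every bounded interval.
\end{cor}

The hypotheses hold for almost every smooth domain. Let $\Omega_0$ be a bounded $C^\infty$ domain with normal $n_0$. Let $h_1,h_2,\ldots\in C^\infty(\partial\Omega_0)$ span a dense subspace of $C^1(\partial\Omega_0)$, with $\sum_l\|h_l\|_{C^r}$ finite for every $r$ and sufficiently small for $r=2$. For $s\in[-1,1]^{\mathbb N}$, let $\Omega_s$ be the domain whose boundary is parametrized by
\[
X_s(y):=y+\sum_ls_lh_l(y)\,n_0(y),\qquad y\in\partial\Omega_0 .
\]

\begin{theo}\label{generic}
For every $A$ satisfying {\bf(A1)}--{\bf(A3)}, the domain $\Omega_s$ satisfies {\bf(IRR)} and {\bf(NP)} for almost every $s$, with respect to the product of the uniform measures.
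\end{theo}

In particular, the expansion holds in a $C^\infty$-dense set of domains, and in a dense set of uniformly convex domains. For the scalar Laplacian, the method of images shows that $S$ is Weyl's boundary term.

Let us state what is not proved. We obtain no rate, and no convergence at a prescribed energy inside a band. We do not verify {\bf(NP)} for any prescribed domain, polygons included. Even for the ordinary billiard, nonperiodicity in all smooth domains is Ivrii's conjecture.

\subsection{Organization of the paper}
Section \ref{sec2} contains estimates on local traces and on wave packets. Section \ref{sec3}, the central one, proves the reflection law and deduces that waves do not return. Theorem \ref{main} and Corollary \ref{coreig} are proved in Section \ref{sec4}, and Theorem \ref{generic} in Section \ref{sec5}.

\section{Some preliminary estimates}\label{sec2}

Put $L:=1/\eps\ge1$, $U:=L\Omega$ and $Y:=[-\frac12,\frac12)^d$. The letter $V$ stands for $U$, a half-space, or $\R^d$. Let $H_V$ be the operator associated with the form
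\[
\fa(u,w):=\int A^{\alpha\beta}\partial_\beta u\cdot\partial_\alpha\bar w
\]
on $H^1_0(V;\mathbb C^N)$, and let $H:=H_{\R^d}$. Functions on $V$ are extended by zero, and functions of $H_V$ act as zero on $L^2(\R^d\setminus V)$. With $P_V(\mu):=1_{[0,\mu]}(H_V)$ and $P:=P_{\R^d}$, we have $\N^\eps(\mu)=\Tr P_U(\mu)$. Constants may depend on $A$, $\Omega$ and an energy cutoff $\Lambda\ge1$, but not on $L$.

We fix the Jackson kernel $K(t):=c\,t^{-4}\sin^4(t/4)$, normalized by $\int K=1$, and set $K_T(t):=TK(Tt)$. This kernel has a finite second moment, and $\widehat K$ is positive on $(-1,1)$ and zero outside.

\subsection{Bloch waves}
See \cite{Ku} for Floquet--Bloch theory. We choose, measurably in $\xi$, eigenbases of $H(\xi)$ which are orthonormal in $L^2(Y)$. Their elements are denoted by $\psi_\zeta$, and integration in $dm$ includes the sum over the basis. A bounded Borel function $a$ on $\B$ defines an operator on $L^2(\R^d)$, still denoted by $a$, which multiplies $\psi_\zeta$ by $a(\zeta)$. For instance, $e^{i\xi\cdot z}$ is the translation $u\mapsto u(\cdot+z)$. By Parseval's identity, for a bounded operator $X$ and a bounded compactly supported function $\varphi$,
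\begin{equation}\label{parseval}
\|X\varphi a\|_\HS^2=\int|a(\zeta)|^2\,\|X(\varphi\psi_\zeta)\|^2\,dm .
\end{equation}
Put $\V_\alpha u:=-i\bigl(A^{\alpha\beta}\partial_\beta u+\partial_\beta(A^{\beta\alpha}u)\bigr)$. For smooth scalar $\varphi$,
\begin{equation}\label{leibniz}
H(\varphi u)=\varphi Hu-i\,\partial_\alpha\varphi\,\V_\alpha u-\partial_\alpha\partial_\beta\varphi\,A^{\alpha\beta}u .
\end{equation}
Thus, after conjugation by $e^{i\xi\cdot y}$, $\V_\alpha$ is the derivative of $H(\xi)$ in $\xi_\alpha$. Let $\fg(\zeta)$ be the minimum of $1$ and the distance from $E$ to the other eigenvalues of $H(\xi)$.

\begin{lem}\label{bloch}
Almost every mode is regular, and $\int_{E\le\Lambda}|\log\fg|\,dm<\infty$. If $\zeta$ is regular with eigenprojection $\Pi$, then $\Pi\V_\alpha\Pi=v_\alpha\Pi$, and $|v|\le C$ for $E\le\Lambda$. If moreover $v\cdot n\ne0$, the set of $p$ with $(\xi+pn,E)\in\B$ is closed and discrete.
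\end{lem}

\begin{proof}
Near a point of $\B$, analytic perturbation theory identifies the nearby eigenvalues with those of a Hermitian matrix which is real analytic in $\xi$ on a ball. Let $q$ be its maximal number of distinct eigenvalues. The function
\[
D:=\sum_{|I|=q}\ \prod_{i<j\in I}(E_i-E_j)^2
\]
is analytic and not identically zero, so $\log D$ is locally integrable. Where $D\ne0$, the multiplicities are locally constant, the modes are regular, and $\fg^2\ge cD$. Compactness gives the first assertion. Differentiating $H(\xi)\Pi(\xi)=E(\xi)\Pi(\xi)$ gives the second. Finally, $H(\xi+pn)-E$ is an entire Fredholm family in $p$, which is invertible for small real $p\neq0$. The analytic Fredholm theorem gives the last assertion.
\end{proof}

\subsection{Local trace estimates}
For an operator $X$ and a measurable set $G$, write $\|X\|_G^2:=\sum_l\|Xe_l\|^2_{H^1(G)}$, where $(e_l)$ is an orthonormal basis. We use Meyers' estimate up to a Lipschitz boundary \cite{Me,Gi}: for some $p>2$ and all $u$ in the domain of $H_V$,
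\[
\|u\|_{W^{1,p}(y+Y)}\le C\bigl(\|u\|_{H^1(y+2Y)}+\|H_Vu\|_{L^2(y+2Y)}\bigr).
\]
We put $\gamma:=1-2/p$.

\begin{lem}\label{local}
If $\|X\|\le1$ and $X=P_V(\Lambda)X$, then $\|X\|_G^2\le C|G|^\gamma$ for every measurable subset $G$ of a unit cube.
\end{lem}

\begin{proof}
Let $M_r\le r$ be the supremum of $\|1_{y+Y}X\|_\HS^2$ over all $y$ and all such $X$ of rank at most $r$. The operator $\Lambda^{-1}H_VX$ is also admissible, so Caccioppoli's inequality gives $\|X\|^2_{y+Y}\le CM_r$. Cut $y+Y$ into cubes of side $\varrho$. Bessel's inequality, applied to the averages on these cubes, and Poincar\'e's inequality give
\[
M_r\le N\varrho^{-d}+C\varrho^2M_r .
\]
Hence $M_r\le C$ for all $r$, and $\|X\|^2_{y+Y}\le C$ for all admissible $X$. Now apply H\"older's inequality and Meyers' estimate to each $Xe_l$, and sum over $l$.
\end{proof}

\begin{lem}\label{locality}
Let $g\in C_c^\infty(\R)$, $y\in V$ and $r=\dist(y,\partial V)$. Then
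\[
\|g(H_V)-g(H)\|_{y+Y}\le C_g(1+r)^{-2}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{local} we may assume that $r$ is large. By finite speed of propagation, $\cos(t\sqrt{H_V})$ and $\cos(t\sqrt H)$ agree on functions supported in $y+Y$ for $|t|\le cr$. Write $g(t^2)$ as a cosine transform. This shows that $X:=g(H_V)-g(H)$ satisfies $\|1_{y+Y}X\|\le C_qr^{-q}$ for every $q$. Cutting into cubes as above,
\[
\|1_{y+Y}X\|_\HS^2\le C_q\varrho^{-d}r^{-2q}+C\varrho^2 .
\]
Take $\varrho\approx r^{-2}$ and $q$ large. The gradient is then controlled by Caccioppoli's inequality, since $HXu=(g_1(H_V)-g_1(H))u$ in $V$, with $g_1(E)=Eg(E)$.
\end{proof}

\subsection{Wave packets}
In this subsection $\delta\ge1$, and $\varphi\in C_c^\infty(V)$ is supported in a ball of radius $C\delta$, with $|\nabla^l\varphi|\le C\delta^{-l}$ for $l\le3$. The mode $\zeta$ is regular, with $E\le\Lambda$. Let $\nu_V$ be the spectral measure of $\varphi\psi_\zeta$ for $H_V$. Its mass is $\|\varphi\psi_\zeta\|^2\le C\delta^d$. By \eqref{leibniz}, $(H_V-E)(\varphi\psi_\zeta)$ has $H^{-1}$ norm at most $C\delta^{d/2-1}$. Therefore
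\begin{equation}\label{moment}
\int\frac{(E'-E)^2}{1+E'}\,d\nu_V(E')\le C\delta^{d-2},\qquad
\int_{|E'-E|>r}|E'-E|\,d\nu_V(E')\le\frac{C\delta^{d-2}}r
\end{equation}
for $0<r\le1$.

\begin{lem}\label{packet}
If $\supp\varphi+t'v\subset V$ for all $t'$ between $0$ and $t$, then
\[
\bigl\|e^{-itH_V}(\varphi\psi_\zeta)-e^{-itE}\varphi(\cdot-tv)\psi_\zeta\bigr\|^2\le C\delta^d\,\frac{\delta+|t|}{\delta^2\fg}.
\]
\end{lem}

\begin{proof}
We may assume $\delta\fg\ge1$. We use the standard two-scale ansatz; see for instance \cite{AP}. By Lemma \ref{bloch}, the equation $(H(\xi)-E)\chi_\alpha=-(\V_\alpha-v_\alpha)\psi_\zeta$ has a solution with $\|\chi_\alpha\|_{H^1(Y)}\le C/\fg$. Put $\varphi_t:=\varphi(\cdot-tv)$ and
\[
u(t):=e^{-itE}\bigl(\varphi_t\psi_\zeta-i\,\partial_\alpha\varphi_t\,\chi_\alpha\bigr).
\]
By \eqref{leibniz}, the terms of $(H-i\partial_t)u$ with fewer than two derivatives of $\varphi$ cancel. The remaining ones have $H^{-1}$ norm at most $C\delta^{d/2-2}/\fg$. By Duhamel's formula, $e^{-itH_V}u(0)-u(t)$ is $O(|t|\delta^{d/2-2}/\fg)$ in $H^{-1}(V)$. It is also $O(\delta^{d/2})$ in $H^1_0(V)$, and we interpolate. The terms containing $\chi_\alpha$ are $O(\delta^{d/2-1}/\fg)$ in $L^2$, which is acceptable.
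\end{proof}

Now let $\varphi\in C_c^\infty(U)$, and define
\[
F_\zeta(\mu):=(\nu_U-\nu_{\R^d})\bigl((-\infty,\mu]\bigr),\qquad
\varpi(\delta,\zeta):=\min\bigl(1,\delta^{-1/8}\fg^{-1/4}\bigr).
\]

\begin{lem}\label{wass}
Let $c\delta\le T\le\delta^{3/2}$. Assume that one of the two sets $\supp\varphi\pm[0,T]v$ lies in $U$. Then
\[
\|K_T*F_\zeta\|_{L^1}\le C\delta^{d-1}\varpi,\qquad
\|F_\zeta\|_{L^1}\le C\delta^dT^{-1}+C\delta^{d-1}\varpi .
\]
\end{lem}

\begin{proof}
The two spectral measures have the same mass. Thus \eqref{moment}, with $r=1/\delta$, gives $\|F_\zeta\|_{L^1}\le C\delta^{d-1}$. By Lemma \ref{packet}, their Fourier transforms differ by at most $C\delta^{d-1/4}\fg^{-1/2}$ on one half of $[-T,T]$. By complex conjugation, the same holds on the other half. So $\nu:=K_T*(\nu_U-\nu_{\R^d})$ has a Fourier transform obeying this bound on all of $\R$. Since $T\ge c\delta$, the measures $K_T*\nu_V$ still satisfy the second inequality in \eqref{moment}.

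The norm $\|K_T*F_\zeta\|_{L^1}$ is the supremum of $\int G\,d\nu$ over $1$-Lipschitz functions $G$ with $G(E)=0$. Let $G_r$ be the product of $G$ and a cutoff adapted to $|E'-E|\le r$. Then $\|\widehat{G_r}\|_{L^1}\le C\|G_r\|_{L^2}^{1/2}\|G_r'\|_{L^2}^{1/2}\le Cr$, so that
\[
\Bigl|\int G\,d\nu\Bigr|\le C\delta^{d-2}r^{-1}+Cr\delta^{d-1/4}\fg^{-1/2}.
\]
The choice $r=\delta^{-7/8}\fg^{1/4}$ gives the first estimate. The second follows from $\|F_\zeta-K_T*F_\zeta\|_{L^1}\le C\delta^d/T$.
\end{proof}

\section{Reflection of Bloch waves at the boundary}\label{sec3}

From now on, a function $\theta$ of the macroscopic variable $x$ acts on $L^2(\R^d)$ as multiplication by $\theta(y/L)$. We use the normalized quantities
\[
\tr:=L^{-d}\Tr,\qquad\|\cdot\|_2:=L^{-d/2}\|\cdot\|_\HS,\qquad W_V(\tau):=e^{-i\tau LH_V}.
\]

\subsection{Limit densities}
Let $\mathcal P$ be the space of operators $X$ which commute with lattice translations and satisfy $[X]:=\|1_YX\|_\HS<\infty$. The number $[X]^2$ is the mean over $\xi$ of the squared Hilbert--Schmidt norms of the fibres of $X$. In particular $[a]^2=\int|a|^2dm$ and $[X^*]=[X]$. For $X\in\mathcal P$ and $\theta\in C_c^\infty(\R^d)$,
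\begin{equation}\label{calc}
\|\theta X\|_2\to\|\theta\|_{L^2}[X],\qquad\|\theta X-X\theta\|_2\to0\qquad(L\to\infty).
\end{equation}
Indeed, in terms of the kernel of $X$, the first limit is the weak convergence of the periodic function $\int|X(y,y')|^2dy'$ to its mean. It may be polarized in $\theta$ and in $X$. The second follows by dominated convergence from
\[
\|\theta X-X\theta\|_2^2=\int_Y\int_{\R^d}|X(y,y')|^2\,L^{-d}\sum_{z\in\Z^d}\Bigl|\theta\Bigl(\frac{y+z}L\Bigr)-\theta\Bigl(\frac{y'+z}L\Bigr)\Bigr|^2dy'\,dy .
\]

Let $\Gamma_1,\dots,\Gamma_J$ be nonnegative operators, depending on $L$, such that
\begin{equation}\label{Gam}
\Gamma_1+\dots+\Gamma_J\le P_U(\Lambda).
\end{equation}
Put $\Gamma_j(\tau):=W_U(\tau)\Gamma_jW_U(-\tau)$. Lemma \ref{local} gives $\|\Gamma_j\|_2\le C$.

\begin{lem}\label{dens}
Along a subsequence, there are functions $f_j\ge0$ on $\R\times\Omega\times\B$, with $\sum_jf_j\le1_{E\le\Lambda}$, such that
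\[
\tr\bigl(\Gamma_j(\tau)\theta a\bigr)\to\int_{\Omega\times\B}\theta\,a\,f_j(\tau)\,dx\,dm
\]
for all $\tau$, all $\theta\in C_c^\infty(\R^d)$ and all bounded $a$ with bounded support. The $f_j$ can be chosen constant along each line $t\mapsto(\tau+t,x+tv,\zeta)$, as long as $x+tv$ stays in $\Omega$.
\end{lem}

\begin{proof}
Fix $\tau$. By \eqref{calc}, the left-hand side defines a functional on finite sums $b=\sum\theta_ia_i$ which is asymptotically bounded by $C\|b\|_{L^2}$. A subsequence therefore converges to some $f_j(\tau)\in L^2$, which vanishes for $x\notin\Omega$. By \eqref{calc} again, the positive quantity $\tr(b^*\Gamma_j(\tau)b)$ tends to $\int|b|^2f_j(\tau)$. Hence $f_j\ge0$ and $\sum f_j\le1$. By \eqref{parseval} and \eqref{moment}, $f_j=0$ for $E>\Lambda$.

Let $\theta\in C_c^\infty(\Omega)$ and let $t$ be small. Lemma \ref{packet}, with $\delta=L$, shows that for each regular $\zeta$, uniformly in $\tau$,
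\[
\bigl\langle\Gamma_j(\tau+t)\,\theta(\cdot-tv)\psi_\zeta,\theta(\cdot-tv)\psi_\zeta\bigr\rangle
=\bigl\langle\Gamma_j(\tau)\theta\psi_\zeta,\theta\psi_\zeta\bigr\rangle+o(L^d).
\]
Integrate against $|a|^2dm$ and use \eqref{parseval}. This gives asymptotic equicontinuity in $\tau$, so that one subsequence serves for all $\tau$. Approximating $v$ uniformly by simple functions, it also gives
\[
\int|\theta(x-tv)|^2|a|^2f_j(\tau+t)=\int|\theta|^2|a|^2f_j(\tau).
\]
Thus $f_j$ is weakly continuous in $\tau$ and solves $(\partial_\tau+v\cdot\nabla)f_j=0$ in $\R\times\Omega$. The last assertion follows.
\end{proof}

A \emph{chord} is a connected component of the intersection of $\Omega$ with a line. If $n(x)$ exists and $v\cdot n(x)\ne0$, then $x$ is an endpoint of a chord of direction $v$, and we extend $f_j$ to $(\tau,x,\zeta)$ by constancy along it. By the area formula, almost every line of direction $v$ meets $\partial\Omega$ finitely many times, and only at such points. Integration along these lines gives
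\begin{equation}\label{green}
\Bigl[\int_{\Omega\times\B}\Phi f_j\Bigr]_{\tau'}^{\tau''}
=\int_{\tau'}^{\tau''}\!\!\int_{\Omega\times\B}f_j\,(\partial_\tau+v\cdot\nabla)\Phi
+\int_{\tau'}^{\tau''}\!\!\int_{\partial\Omega\times\B}\Phi f_j\,(v\cdot n)
\end{equation}
for every bounded Borel function $\Phi$ which is uniformly Lipschitz along the chords.

\subsection{The reflection law}

\begin{prop}\label{reflection}
Let $0<\eta<1$ and $M:=\eta^{-2}$. For almost every $(\tau,x)\in\R\times\partial\Omega$ the following holds. Let $q_j^\pm:\B\to[0,1]$ be Borel functions such that
\[
q_j^+(\zeta')\le q_j^-(\zeta)+|p|/M
\]
for every reflection $\zeta\to\zeta'$ at $x$ with transfer $p$. Then
\begin{equation}\label{refl}
\sum_j\int q_j^+f_j\,(v\cdot n)_+\,dm\le\sum_j\int q_j^-f_j\,(v\cdot n)_-\,dm+C\eta^\gamma .
\end{equation}
The constant depends neither on $\eta$, nor on $J$, nor on the $\Gamma_j$.
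\end{prop}

\begin{proof}
Fix a finite set $Z\subset\Z^d$, and a number $R\ge1$ with $|z|\le R$ on $Z$. Let $\Sigma_Z$ be the set of $x\in\partial\Omega$ at which $n(x)$ exists and $|z\cdot n(x)|\le\eta$ for all $z\in Z$. Let
\[
q_j(\xi,E)=\sum_{z\in Z}c_{j,z}(E)e^{i\xi\cdot z},\qquad|q_j|\le1,
\]
with continuous coefficients. In Steps 1 and 2 we prove that
\begin{equation}\label{slab}
\Bigl|\sum_j\int q_jf_j\,(v\cdot n)\,dm\Bigr|\le C\eta^\gamma\qquad\text{almost everywhere on }\R\times\Sigma_Z.
\end{equation}

\emph{Step 1: a conservation law.} For $u$ in the domain of $H_U$ and $w\in H^1(\R^d)$, put
\[
\fb(u,w):=\fa(u,w)-\langle H_Uu,w\rangle .
\]
This is zero if $w$ vanishes near $\partial U$. Let $a=a(\xi)$ be a combination of lattice translations, let $\chi\in C_c^\infty(\R\times\R^d)$ be real, and put $\Phi:=\chi(\tau,\cdot)a$. Since $\fa(u,a^*w)=\fa(au,w)$, any $u=W_U(\tau)u_0$ with $u_0=P_U(\Lambda)u_0$ satisfies
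\begin{multline}\label{cons}
\frac d{d\tau}\langle\Phi u,u\rangle=\langle\partial_\tau\chi\,au,u\rangle
-i\int(\partial_\alpha\chi)\bigl(\tau,\tfrac yL\bigr)\bigl(A^{\alpha\beta}\partial_\beta(au)\cdot\bar u-A^{\beta\alpha}au\cdot\partial_\beta\bar u\bigr)dy\\
+iL\bigl(\fb(u,\Phi^*u)-\overline{\fb(u,\Phi u)}\bigr).
\end{multline}

Fix $g_*\in C_c^\infty(-1,\Lambda+1)$ with $0\le g_*\le1$ and $g_*=1$ on $[0,\Lambda]$. Write $g_*^2=\sum_ig_i^2$, where the $g_i$ are real, smooth and supported in short intervals, and pick $e_i\in\supp g_i$. Apply \eqref{cons} with $a=a_{ij}:=q_j(\xi,e_i)$, and with $u_0$ running over the images of an orthonormal basis under $g_i(H_U)\Gamma_j^{1/2}$. Sum over this basis and over $i$ and $j$, multiply by $L^{-d}$, and integrate in $\tau$. The left-hand side gives zero. Two facts will be used repeatedly. First, $a_{ij}$ has norm at most one on $L^2$ and commutes with $\nabla$. Second, by \eqref{Gam}, the whole family of functions $u$ satisfies
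\begin{equation}\label{family}
\sum_u\langle\cdot,u\rangle u\le P_U(\Lambda).
\end{equation}
So Lemma \ref{local} bounds the sums over $u$, uniformly in $J$ and in the partition $(g_i)$.

Consider the second term on the right of \eqref{cons}. A neighbourhood of $\partial\Omega$ of width $r$ contributes $O(r)+o(1)$. We may therefore replace $\partial_\alpha\chi(\tau,\cdot)$ by a function $\theta_\alpha\in C_c^\infty(\Omega)$. Lemma \ref{locality} then allows us to replace $g_i(H_U)$ by $g_i(H)$. The operators $g_i(H)$ and $\partial_\beta g_i(H)$ are bounded and belong to $\mathcal P$, so by \eqref{calc} they commute asymptotically with $\theta_\alpha$. Up to $o(1)$, the term becomes
\[
\sum_j\tr\bigl(\Gamma_j(\tau)\theta_\alpha G_{j\alpha}\bigr),\qquad G_{j\alpha}:=\sum_ig_i(H)\V_\alpha a_{ij}\,g_i(H).
\]
In the eigenbasis of $H(\xi)$, the fibre of $G_{j\alpha}$ is a matrix of bounded size, with the bounded entries
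\[
\sum_ig_i(E)g_i(E')\,q_j(\xi,e_i)\,\langle\V_\alpha\psi_\zeta,\psi_{\zeta'}\rangle_Y .
\]
When the mesh of the partition tends to zero, the entries with $E\ne E'$ eventually vanish. Lemma \ref{bloch} and dominated convergence give $[G_{j\alpha}-g_*^2v_\alpha q_j]\to0$. The first term on the right of \eqref{cons} is treated in the same way.

Let $L\to\infty$, and then let the mesh tend to zero. The first two terms converge to $\sum_j\iint q_jf_j(\partial_\tau+v\cdot\nabla)\chi$. By \eqref{green},
\begin{equation}\label{flux}
\Bigl|\iint_{\R\times\partial\Omega}\chi\sum_j\int q_jf_j(v\cdot n)\,dm\Bigr|
\le\sup_{(g_i)}\limsup_{L\to\infty}L^{1-d}\!\int\sum_u\bigl(|\fb(u,\Phi u)|+|\fb(u,\Phi^*u)|\bigr)d\tau .
\end{equation}

\emph{Step 2: the boundary terms.} Take a partition of unity $(\vartheta_l)$ of $\R^d$, with bounded gradients, subordinate to balls $B_l$ of radius $R$ whose doubles have bounded overlap. We estimate $\fb(u,w)$ for $w=\vartheta_l\Phi u$ and $w=\vartheta_l\Phi^*u$. Only the balls meeting $\partial U$ matter. Put $\chi_l:=\sup_{y\in2B_l}(|\chi|+L^{-1}|\nabla\chi|)(\tau,y/L)$. By Lemma \ref{local}, we always have
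\begin{equation}\label{badball}
\sum_u|\fb(u,w)|\le C\chi_lR^d .
\end{equation}

Call $x\in\partial\Omega$ \emph{good} if $x\in\Sigma_Z$ and, with $t(y):=(y-Lx)\cdot n(x)$,
\[
\{t>\eta\}\subset U\subset\{t>-\eta\}\qquad\text{inside the ball }B(Lx,10R).
\]
Every point of $\Sigma_Z$ is good for large $L$, because the boundary is differentiable there.

Suppose that $2B_l$ contains $Lx$ for some good $x$. A translation by $z\in Z$ changes $t$ by at most $\eta$. Hence $w=0$ where $t\le-2\eta$. Moreover, the values of $w$ in the slab $\{|t|\le2\eta\}$ involve only those of $u$ in $G:=\{|t|\le3\eta\}\cap2B_l$. Since $a_{ij}$ is a contraction,
\[
\|w\|_{H^1(|t|\le2\eta)}\le C\chi_l\|u\|_{H^1(G)}.
\]
Let $\omega(t)$ equal $1$ for $t\le3\eta/2$ and $0$ for $t\ge2\eta$, with $|\omega'|\le C/\eta$. Then $\fb(u,w)=\fb(u,\omega w)$. Poincar\'e's inequality across the slab gives $\|\omega w\|_{H^1}\le C\|w\|_{H^1(|t|\le2\eta)}$. Therefore
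\[
|\fb(u,w)|\le C\chi_l\bigl(\|u\|_{H^1(G)}^2+\|H_Uu\|^2_{L^2(G)}\bigr).
\]
The set $G$ is covered by $CR^{d-1}$ unit cubes, each of which meets it in measure at most $C\eta$. By \eqref{family} and Lemma \ref{local},
\begin{equation}\label{goodball}
\sum_u|\fb(u,w)|\le C\chi_l\,\eta^\gamma R^{d-1}.
\end{equation}

For large $L$, the area of $\partial U\cap2B_l$ is at least $cR^{d-1}$. Use \eqref{goodball} when this set contains a good point, and \eqref{badball} otherwise. By dominated convergence, the right-hand side of \eqref{flux} is at most
\[
C\iint_{\R\times\partial\Omega}|\chi|\,\bigl(\eta^\gamma+R\,1_{\partial\Omega\setminus\Sigma_Z}\bigr)d\sigma\,d\tau .
\]
Since $\chi$ is arbitrary, \eqref{slab} follows.

\emph{Step 3: conclusion.} By separability, we may fix $(\tau,x)$, outside a null set, such that \eqref{slab} holds for all $Z$ with $x\in\Sigma_Z$ and for all admissible $(q_j)$. For $q:\mathbb T^*\times\R\to[0,1]$, put
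\[
q^\sharp(\xi,E):=\sup_{p}\bigl(q(\xi+pn,E)-|p|/M\bigr)\ge q(\xi,E).
\]
If $q$ is continuous, then $q^\sharp$ is continuous, takes values in $[0,1]$, and is $1/M$-Lipschitz in the direction $n$. Convolving it in that direction with $K_\eta$ changes it by at most $C/(\eta M)=C\eta$. The resulting function has only frequencies with $|z\cdot n|\le\eta$. It is the locally uniform limit of its Fej\'er means in $\xi$, to which \eqref{slab} applies. As $\sum f_j\le1_{E\le\Lambda}$, we obtain
\[
\sum_j\int q_jf_j(v\cdot n)_+\,dm\le\sum_j\int q_j^\sharp f_j(v\cdot n)_-\,dm+C\eta^\gamma
\]
for all continuous $q_j$ with values in $[0,1]$. Only $|p|\le M$ matters in the definition of $q^\sharp$, so this inequality extends by decreasing limits to upper semicontinuous $q_j$.

Finally, take $q_j=q_j^+1_{C_j}$, where $C_j$ is a compact set of regular modes with $v\cdot n>0$ on which $q_j^+$ is continuous. The hypothesis gives $q_j^\sharp\le q_j^-$ at the regular modes with $v\cdot n<0$. By Lusin's theorem, $C_j$ can be chosen to carry almost all of the measure $f_j(v\cdot n)_+dm$. This proves \eqref{refl}.
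\end{proof}

\subsection{Waves do not return}\label{noreturn}
Fix $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$. Let $a$ be the indicator function of the regular modes with $E\le\Lambda$ and $v\ne0$. Choose $\tau_1>0$ so that $2\tau_1|v|<\dist(\supp\varphi,\partial\Omega)$ for these modes, and put $\tau_0:=\tau_1/4$.

Given a small $b>0$, write $\varphi^2=\sum\varphi_i^2$, where the $\varphi_i\ge0$ are smooth, with supports of diameter at most $b$. Write $a=\sum a_l$, where the $a_l$ are indicator functions of Borel sets on which $(\xi,E,v)$ varies by at most $b$. Both sums are finite. For $j=(i,l)$, let $\theta_j\in C_c^\infty(\Omega;[0,1])$ equal $1$ on
\[
\{x+tv(\zeta):\ x\in\supp\varphi_i,\ a_l(\zeta)=1,\ |t|\le\tau_0\},
\]
with support within distance $b$ of this set. Put
\[
B_j:=\varphi_ia_l,\qquad\Theta_j:=\theta_ja_l\theta_j,
\]
so that $0\le\Theta_j\le1$.

\begin{prop}\label{return}
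Assume {\bf(NP)}, and let $V=U$ or $V=\R^d$.
\begin{enumerate}
\item If $|\tau|\le\tau_0$, then $\|(1-\Theta_j)^{1/2}W_V(\tau)B_j\|_2\to0$ as $L\to\infty$.
\item If $\tau>\tau_0$, then $\displaystyle\lim_{b\to0}\limsup_{L\to\infty}\sum_j\|\Theta_j^{1/2}W_V(\tau)B_j\|_2^2=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let first $V=U$, and put $\Gamma_j:=P_U(\Lambda+1)B_jB_j^*P_U(\Lambda+1)$. Since $\sum B_jB_j^*\le\varphi^2\le1$, condition \eqref{Gam} holds with $\Lambda+1$ in place of $\Lambda$. By \eqref{moment}, $\|B_j-P_U(\Lambda+1)B_j\|_2\to0$. From any sequence $L\to\infty$, extract a subsequence as in Lemma \ref{dens}. By \eqref{calc},
\[
f_j(0)=\varphi_i^2a_l,\qquad\|B_j\|_2^2\to\int\varphi_i^2a_l,\qquad\|\Theta_j^{1/2}W_U(\tau)B_j\|_2^2\to\int\theta_j^2a_lf_j(\tau).
\]
For $|\tau|\le\tau_0$, free transport shows that the last integral is at least $\int\varphi_i^2a_l$. This proves (1).

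Let $\tau>\tau_0$, $0<\eta<1$ and $M=\eta^{-2}$. The \emph{cost} of a trajectory is the sum of $(1+|p|)/M$ over its reflections. Let $\mathcal T_j:=\supp\theta_j\times\{a_l=1\}$. For $0\le t\le\tau$, let $\Phi_j(t,x,\zeta)$ be the supremum of $(1-\text{cost})_+$ over the trajectories which start from $(x,\zeta)$ at time $t$ and lie in $\mathcal T_j$ at time $\tau$. If there is no such trajectory, set $\Phi_j=0$. By Lemma \ref{bloch}, only finitely many trajectories from a given point have cost less than one. So $\Phi_j$ is Borel, by the Lusin--Novikov theorem.

The function $\Phi_j$ is constant along the chords, and $\Phi_j(\tau)=1_{\mathcal T_j}$. At a reflection,
\[
\Phi_j(t,x,\zeta')\le\Phi_j(t,x,\zeta)+(1+|p|)/M .
\]
Apply Proposition \ref{reflection} with $q_j^+=\Phi_j$ and $q_j^-=\min(1,\Phi_j+1/M)$, and then \eqref{green}. We get
\begin{equation}\label{dyn}
\sum_j\int\theta_j^2a_lf_j(\tau)\le\sum_j\int\Phi_j(0)\,\varphi_i^2a_l+C\tau\eta^\gamma ,
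\end{equation}
with $C$ independent of $b$.

For $(x,\zeta)$ with $\varphi(x)a(\zeta)\ne0$, consider the segment $I:=\{(x+tv,\zeta):|t|\le\tau_0\}$. If $\varphi_i(x)a_l(\zeta)\ne0$, then $\mathcal T_j$ lies within distance $Cb$ of $I$. Thus the sum on the right of \eqref{dyn} is at most the measure of the set of these $(x,\zeta)$ from which some trajectory of cost less than one ends, at time $\tau$, within distance $Cb$ of $I$.

Each point has finitely many such trajectories. So, as $b\to0$, this set decreases to the set of points from which one of them ends on $I$. That trajectory has at least one reflection, because $v\ne0$ and $\tau>\tau_0$. Shortening or extending its last segment shows that $(x,\zeta)$ is periodic. By {\bf(NP)}, the limit set is null. Letting $b\to0$, and then $\eta\to0$, proves (2).

Let now $V=\R^d$. For $|\tau|\le\tau_0$, Lemma \ref{packet} gives $\|(W_U(\tau)-W_{\R^d}(\tau))B_j\|_2\to0$, and (1) follows. The same lemma bounds the upper limit in (2) by $\sum_j\int\theta_j^2(x+\tau v)\varphi_i^2(x)a_l$. The integrand vanishes unless $(\tau-\tau_0)|v|\le Cb$, so this tends to zero with $b$.
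\end{proof}

\section{A first-order asymptotic expansion of the eigenvalues}\label{sec4}

Fix $\Lambda$. For $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$, put
\[
X_\varphi(\mu):=\Tr\varphi\bigl(P_U(\mu)-P(\mu)\bigr)\varphi .
\]
If $\varphi(\cdot/L)$ satisfies the assumptions of Section 2.3 at the scale $\delta$, then for $\mu\le\Lambda$,
\begin{equation}\label{low}
X_\varphi(\mu)=\int_{E\le\Lambda+1}F_\zeta(\mu)\,dm+O(\delta^{d-2}).
\end{equation}
Indeed, by \eqref{parseval}, the error is the difference of the two numbers $\|(1-P(\Lambda+1))\varphi P_V(\mu)\|_\HS^2$, for $V=U$ and $V=\R^d$. The second is $O(\delta^{d-2})$ by \eqref{parseval} and \eqref{moment}. For the first, \eqref{leibniz} shows that an eigenfunction $e$ of $H_U$, with eigenvalue at most $\Lambda$, satisfies
\[
\|(1-P(\Lambda+1))\varphi e\|\le C\delta^{-1}\|e\|_{H^1(L\supp\varphi)} .
\]
We sum the squares over $e$ by Lemma \ref{local}. In this section, Lemma \ref{wass} and Section \ref{noreturn} are used with the cutoff $\Lambda+1$.

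\subsection{The interior}

\begin{prop}\label{interior}
Assume {\bf(NP)}. For fixed $\varphi$, $L^{1-d}\|X_\varphi\|_{L^1(0,\Lambda)}\to0$.
\end{prop}

\begin{proof}
We use \eqref{low} with $\delta=L$. The modes with $v=0$ contribute $o(L^{d-1})$, by Lemma \ref{wass} with $T=L^{3/2}$ and dominated convergence. It remains to estimate $F:=\int aF_\zeta\,dm$. Its derivative is the real measure
\[
\nu:=\Tr\bigl(\varphi a\varphi\,(dP_U-dP)\bigr),
\]
whose total variation is at most $CL^d$. Lemma \ref{wass}, with $T=\tau_1L$, gives
\begin{equation}\label{short}
\|K_{\tau_1L}*F\|_{L^1}=o(L^{d-1}).
\end{equation}
Moreover $F-K_{\tau_1L}*F=h_0(L\cdot)*\nu$, where $h_0:=1_{[0,\infty)}-K_{\tau_1}*1_{[0,\infty)}\in L^1(\R)$. It therefore suffices to show that
\[
\mathcal I:=\bigl\{h\in L^1(\R):\ \|h(L\cdot)*\nu\|_{L^1}=o(L^{d-1})\bigr\}
\]
is all of $L^1(\R)$. This subspace is closed, and invariant under translations and complex conjugation. By Wiener's Tauberian theorem, it is enough to find, for each $\tau\ge0$, some $h\in\mathcal I$ with $\widehat h(\tau)\ne0$.

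By \eqref{short} and Bernstein's inequality, $K_{\tau_1}\in\mathcal I$. This settles the case $\tau<\tau_1$. For $\tau\ge\tau_1$, take $h(t)=e^{i\tau t}g(t)^2$, where $g\not\equiv0$ is real and $\widehat g\in C_c^\infty(-\tau_0,\tau_0)$. Then $\widehat h(\tau)=\int g^2>0$. We claim that, for both $V=U$ and $V=\R^d$,
\begin{equation}\label{claim}
L^{1-d}\int\bigl|\Tr\bigl(\varphi a\varphi\,h(L(\mu-H_V))\bigr)\bigr|\,d\mu\to0 .
\end{equation}

By \eqref{calc}, both $\varphi a\varphi$ and $\sum_jB_jB_j^*=\sum_i\varphi_ia\varphi_i$ differ from $a\varphi^2a$ by $o(L^d)$ in trace norm. So we may replace the former by the latter in \eqref{claim}. With $g_\mu:=g(L(\mu-H_V))$, the $j$-th term has modulus $|\langle W_V(\tau)g_\mu B_j,g_\mu B_j\rangle_\HS|$. Inserting $1=\Theta_j+(1-\Theta_j)$, we bound it by
\[
\|g_\mu B_j\|_\HS\Bigl(\|\Theta_j^{1/2}W_V(\tau)g_\mu B_j\|_\HS+\|(1-\Theta_j)^{1/2}g_\mu B_j\|_\HS\Bigr).
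\]
For any bounded operator $X$, Plancherel's theorem gives
\[
L^{1-d}\int\|Xg_\mu B_j\|_\HS^2\,d\mu=\frac1{2\pi}\int|\widehat g(t)|^2\,\|XW_V(t)B_j\|_2^2\,dt .
\]
Also $\sum_j\|B_j\|_2^2\le C$, uniformly in $b$. By the Cauchy--Schwarz inequality, the square of the left-hand side of \eqref{claim} is at most
\[
C\int_{-\tau_0}^{\tau_0}\sum_j\Bigl(\|\Theta_j^{1/2}W_V(\tau+t)B_j\|_2^2+\|(1-\Theta_j)^{1/2}W_V(t)B_j\|_2^2\Bigr)dt+o(1).
\]
The integrand is bounded, and $\tau+t>\tau_0$. Let $L\to\infty$ and then $b\to0$. Fatou's lemma and Proposition \ref{return} give \eqref{claim}.
\end{proof}

\subsection{Compactness}
Fix a Whitney decomposition of $\Omega$ into dyadic cubes $Q$ of side $\delta_Q$, with
\[
c_0^{-1}\delta_Q\le\dist(Q,\partial\Omega)\le Cc_0^{-1}\delta_Q ,
\]
where $c_0$ is small in terms of the Lipschitz character of $\Omega$. Take $\varphi_Q\in C_c^\infty(2Q)$, $\varphi_Q\ge0$, with $\sum\varphi_Q^2=1$ in $\Omega$ and $|\nabla^l\varphi_Q|\le C\delta_Q^{-l}$ for $l\le 3$. For a unit vector $\omega$, let $\ell_Q(\omega)\ge\delta_Q$ be the supremum of those $\ell$ for which one of the two sets $2Q\pm[0,\ell]\omega$ lies in $\Omega$.

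\begin{lem}\label{chords}
We have $\sum_Q|Q|/\ell_Q(\omega)\le C$, uniformly in $\omega$.
\end{lem}

\begin{proof}
Let $\ell(x)$ be the length of the chord through $x$ in the direction $\omega$. The integral of $1/\ell$ over a line counts the chords on that line. Hence, by the area formula,
\[
\int_\Omega\frac{dx}{\ell(x)}\le\int_{\partial\Omega}|\omega\cdot n|\,d\sigma\le C .
\]
The cone property provides $r_0,c_1>0$ with the following feature. For each of the cubes $Q$, apart from finitely many, there is a unit vector $e$ such that $B(y+te,c_1t)\subset\Omega$ whenever $y\in\Omega$, $\dist(y,Q)\le2r_0$ and $0<t\le r_0$.

Take $t=3\sqrt d\,\delta_Q/c_1$. If $c_0$ is small, then $t\le\frac12\dist(Q,\partial\Omega)$. The cubes $Q':=Q-te$ then lie in $\Omega$, at a distance from $\partial\Omega$ comparable to $\delta_Q$, so they have bounded overlap. Let $x\in Q'$ and $|t'|\le r_0$. If $x+t'\omega\in\Omega$, then $2Q+t'\omega\subset B(x+t'\omega+te,c_1t)\subset\Omega$. Thus $\ell_Q\ge\min(\ell(x)/2,r_0)$, and
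\[
\frac{|Q|}{\ell_Q}\le\int_{Q'}\Bigl(\frac2{\ell(x)}+\frac1{r_0}\Bigr)dx .
\]
Summing over $Q$ proves the lemma.
\end{proof}

\begin{prop}\label{compact}
Assume {\bf(NP)}. Every sequence $\eps\to0$ has a subsequence along which $R^\eps$ converges in $L^1(0,\Lambda)$.
\end{prop}

\begin{proof}
Let $R\ge1$ be large and $r>0$ small, with $L>R/r$. Put $\vartheta:=\sum_{L\delta_Q<R}\varphi_Q^2$. Then
\[
L^{d-1}R^\eps=\Bigl(\Tr\vartheta(P_U-P)+\Tr(1_UP)-\rho|U|\Bigr)+\sum_{R/L\le\delta_Q\le r}X_{\varphi_Q}+\sum_{\delta_Q>r}X_{\varphi_Q}.
\]
The cells $z+Y$ contained in $U$ cancel in $\Tr(1_UP)-\rho|U|$. Hence the bracket is a signed sum of four nondecreasing functions of $\mu$, each bounded on $[0,\Lambda]$ by $CRL^{d-1}$, by Lemma \ref{local}. After division by $L^{d-1}$, it stays in a compact subset of $L^1(0,\Lambda)$, by Helly's theorem. The last sum is finite, and is $o(L^{d-1})$ in $L^1$ by Proposition \ref{interior}.

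For the middle sum, use \eqref{low} and Lemma \ref{wass}, with
\[
\delta=L\delta_Q,\qquad T=\min\Bigl(\frac{L\,\ell_Q(v/|v|)}{2|v|},\ \delta^{3/2}\Bigr).
\]
There are at most $C\delta_Q^{1-d}$ cubes of side $\delta_Q$. So $L^{1-d}$ times the $L^1$ norm of the middle sum is at most
\[
C\int_{E\le\Lambda+1}\Bigl(|v|\sum_{\delta_Q\le r}\frac{|Q|}{\ell_Q(v/|v|)}+\sum_{i\ge0}\varpi(2^iR,\zeta)\Bigr)dm+\frac CR .
\]
The first sum is bounded and tends to zero with $r$, by Lemma \ref{chords}. The second is bounded by $C(1+|\log\fg|)$ and tends to zero as $R\to\infty$. By Lemma \ref{bloch} and dominated convergence, the whole expression is arbitrarily small, uniformly in $L$. The proposition follows.
\end{proof}

\subsection{The boundary term}
For $g\in C_c^\infty(\R)$, put $D_V(y):=\Tr(1_{y+Y}\,g(H_V))$. Then $D_{\R^d}\equiv\rho(g):=\int g\,d\rho$. If $\tilde g\in C_c^\infty(\R)$ equals $1$ on $\supp g$, then $D_V(y)$ is the Hilbert--Schmidt product of $1_{y+Y}g(H_V)$ and $1_{y+Y}\tilde g(H_V)$. So Lemmas \ref{local} and \ref{locality} give
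\begin{equation}\label{decay}
|D_V(y)-\rho(g)1_V(y)|\le C(1+\dist(y,\partial V))^{-2}.
\end{equation}
Let $\Pi(y,n,t):=\{y':(y'-y)\cdot n>-t\}$ be the half-space with normal $n$ in which $y$ lies at depth $t$. We define
\begin{equation}\label{defs}
s(g,n):=\int_\R\Bigl(\int_YD_{\Pi(y,n,t)}(y)\,dy-\rho(g)1_{t>0}\Bigr)dt .
\end{equation}

\begin{prop}\label{smooth}
Assume {\bf(IRR)}. Then
\[
L^{1-d}\bigl(\Tr g(H_U)-\rho(g)|U|\bigr)\to\int_{\partial\Omega}s(g,n(x))\,d\sigma(x).
\]
\end{prop}

\begin{proof}
We first note a continuity property. Let $V_i$ be half-spaces or lattice translates of dilates of $\Omega$. Suppose that they converge to a half-space $\Pi$, in the following sense: in any fixed ball, $V_i$ eventually lies between any two translates of $\Pi$ which strictly enclose $\partial\Pi$. If $y_i\to y$, then $D_{V_i}(y_i)\to D_\Pi(y)$.

Indeed, $C_c^\infty(\Pi)$ is eventually admissible, and weak limits of elements of $H^1_0(V_i)$ belong to $H^1_0(\Pi)$. So the resolvents converge strongly, and so do the operators $g(H_{V_i})$. Approximate by averages on small cubes, as in Lemma \ref{locality}. This shows that $1_{y+Y}g(H_{V_i})$ converges in Hilbert--Schmidt norm, and the same holds for $\tilde g$. Lemma \ref{local} allows us to move the cube from $y$ to $y_i$.

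Now write
\[
\Tr g(H_U)-\rho(g)|U|=\int_{\R^d}\bigl(D_U-\rho(g)1_U\bigr)dy .
\]
By \eqref{decay} and a partition of unity, it suffices to work in a chart where $\Omega$ is an epigraph in a direction $e$. There we write $y=Lx+te$, with $x\in\partial\Omega$, so that $dy=L^{d-1}(e\cdot n)\,d\sigma\,dt$. The integrand is $O((1+|t|)^{-2})$. Fix $t$, and put
\[
G(x,y):=D_{\Pi(y+te,\,n(x),\,te\cdot n(x))}(y+te).
\]
This function is bounded, and continuous and periodic in $y$. At a point of differentiability $x$, the continuity property gives $D_U(Lx+te)-G(x,Lx)\to0$: argue along subsequences on which $Lx$ converges modulo $\Z^d$.

For $z\in\Z^d\setminus\{0\}$, the tangential gradient of $x\mapsto z\cdot x$ is nonzero almost everywhere, by {\bf(IRR)}. By the coarea formula and the Riemann--Lebesgue lemma, $e^{2\pi iLz\cdot x}$ tends weakly to zero on $\partial\Omega$. Approximating $G$ by its Fej\'er means in $y$, we find that $G(x,Lx)$ tends weakly to $\int_YG(x,y)\,dy$. Dominated convergence in $t$, followed by the substitution $t'=te\cdot n$, gives the result.
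\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{coreig}}
The function $R^\eps$ vanishes for $\mu<0$, and
\[
-\int g'R^\eps\,d\mu=L^{1-d}\bigl(\Tr g(H_U)-\rho(g)|U|\bigr).
\]
By Proposition \ref{compact} and a diagonal argument, every sequence $\eps\to0$ has a subsequence along which $R^\eps$ converges in $L^1_{loc}(\R)$. By Proposition \ref{smooth}, every limit satisfies \eqref{formS} and vanishes on $(-\infty,0)$. The limit is therefore unique, which proves Theorem \ref{main}.

We turn to the corollary. The regular modes form countably many connected analytic graphs. On each of them, either $E$ is constant or $v\ne0$ almost everywhere. So $d\rho$ is the sum of an atomic and an absolutely continuous measure. For almost every $\kappa$, with $\mu=\mu^0(\kappa)$, one of two cases occurs: either $\kappa=\rho(\mu)$ and $0<\rho'(\mu)<\infty$, or $\rho(\mu-)<\kappa<\rho(\mu)$. In the first case $\mu$ avoids any prescribed Lebesgue null set. Note also that $\eps^2\lambda^{\eps,k}\le\mu'$ if and only if $\N^\eps(\mu')\ge\kappa|\Omega|\eps^{-d}$.

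For each $t$, $R^\eps(\cdot+\eps t)\to S$ in $L^1_{loc}$. From any sequence, extract a subsequence along which this convergence holds almost everywhere for all rational $t$. In the first case we then have, for almost every $\kappa$,
\[
\eps^{d-1}\bigl(\N^\eps(\mu+\eps t)-\kappa|\Omega|\eps^{-d}\bigr)\to|\Omega|\rho'(\mu)\,t+S(\mu).
\]
The limit changes sign at $t=\mu^1(\kappa)$, so $r^\eps(\kappa)\to0$.

In the second case, suppose that $|\eps^2\lambda^{\eps,k}-\mu|>\eps t$ for some fixed $t>0$ and arbitrarily small $\eps$. Then $|R^\eps|\ge c/\eps$ on one of the intervals $(\mu-\eps t,\mu)$ and $(\mu,\mu+\eps t)$. This contradicts the convergence of $R^\eps$ in $L^1$. Thus $r^\eps\to0$ almost everywhere along the subsequence, and the corollary follows. \qed

\section{Almost every domain is nonperiodic}\label{sec5}

We prove Theorem \ref{generic}. Given finitely many distinct points of $\partial\Omega_0$, the combinations of $h_1,\dots,h_J$ realize arbitrary $1$-jets at these points once $J$ is large, by density. In particular, for fixed $y$, the $1$-jet of $\sum s_lh_l$ at $y$ has an absolutely continuous law. So the normal at $X_s(y)$ is almost surely not rational, and Fubini's theorem gives {\bf(IRR)}.

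For {\bf(NP)}, it suffices to consider starting points $(X_s(y),\zeta)$ on the boundary, with $v\cdot n>0$. Fix $r$ and $J$. Consider the periodic trajectories with $r$ reflections for which $h_1,\dots,h_J$ realize arbitrary $1$-jets at the distinct reflection points. Every periodic trajectory belongs to one of these classes. By Fubini's theorem we may free only $s=(s_1,\dots,s_J)$, and keep the other parameters fixed.

Lift the quasimomenta to $\R^d$. A trajectory is then described by
\[
x_i=x_{i-1}+t_iv_{i-1},\qquad\xi_i=\xi_{i-1}+p_in_i,\qquad1\le i\le r .
\]
Here $x_i\in\partial\Omega_s$ has normal $n_i$, the modes $(\xi_i,E)$ have velocities $v_i$, and $t_i>0$. All incidences are transversal. By the implicit function theorem, these quantities are locally smooth functions of $(s,y,\xi_0)$, and countably many such local branches cover all trajectories.

Since $v_0\ne0$, we may use coordinates $(s,E,w)$ with $w\in\R^{2d-2}$. For fixed $s$ and $E$, each step $(x_{i-1},\xi_{i-1})\mapsto(x_i,\xi_i)$ is a local diffeomorphism, because it can be reversed in the same way. Hence $w\mapsto x_i$ is a submersion onto $\partial\Omega_s$. As $d\ge2$, this gives
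\begin{equation}\label{subm}
\partial_wx_i\ne0 .
\end{equation}

Suppose that the periodic trajectories of one branch form a set $\mathcal Z$ of positive measure. After shrinking $\mathcal Z$, we may assume that $x_r=x_0$ and $\xi_r=\xi_0+2\pi z$ on $\mathcal Z$, for a fixed $z\in\Z^d$. We may also assume that the partition of $\{1,\dots,r\}$ into classes of equal points $x_i$ is the same throughout $\mathcal Z$. We shall use repeatedly the following fact: if a smooth function vanishes almost everywhere on $\mathcal Z$, then so do its derivatives.

Introduce the action and the period,
\[
\mathcal A:=\sum_{i=1}^r\xi_{i-1}\cdot(x_i-x_{i-1})-2\pi z\cdot x_0,\qquad T:=\sum_{i=1}^rt_i>0 .
\]
We have $d\xi_{i-1}\cdot(x_i-x_{i-1})=t_i\,dE$. We also have $n_i\cdot dx_i=\sum_l\tilde h_l(x_i)\,ds_l$, where $\tilde h_l$ is the normal velocity of $\partial\Omega_s$ with respect to $s_l$. It equals $h_l$ times a smooth nonvanishing factor which does not depend on $l$. Summation by parts gives, almost everywhere on $\mathcal Z$,
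\begin{equation}\label{action}
\mathcal A=-\sum_ip_i\,n_i\cdot x_i,\qquad d\mathcal A=T\,dE-\sum_lM_l\,ds_l,\qquad M_l:=\sum_ip_i\tilde h_l(x_i).
\end{equation}
Thus $\partial_w\mathcal A=0$, and $\partial_wM_l=-\partial_{s_l}\partial_w\mathcal A=0$, almost everywhere on $\mathcal Z$.

For each class $c$, let $y_c$ be one of its points $x_i$, and let $P_c:=\sum_{i\in c}p_i$ be the total transfer there. Then $M_l=\sum_cP_c\tilde h_l(y_c)$ on $\mathcal Z$, and so
\[
\sum_c\Bigl(\partial_wP_c\;\tilde h_l(y_c)+P_c\,\nabla\tilde h_l(y_c)\cdot\partial_wy_c\Bigr)=0,\qquad1\le l\le J,
\]
almost everywhere on $\mathcal Z$. The $\tilde h_l$ realize arbitrary $1$-jets at the points $y_c$. Therefore $P_c\,\partial_wy_c=0$, and by \eqref{subm} every $P_c$ vanishes.

The first identity in \eqref{action} now gives $\mathcal A=0$ almost everywhere on $\mathcal Z$. Hence $T=\partial_E\mathcal A=0$ almost everywhere on $\mathcal Z$, a contradiction. So $\mathcal Z$ is null, and Theorem \ref{generic} is proved. \qed

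\begin{thebibliography}{99}

\bibitem{AC} G. Allaire and C. Conca, Bloch wave homogenization and spectral asymptotic analysis, \emph{J. Math. Pures Appl.} 77 (1998).

\bibitem{AP} G. Allaire and A. Piatnitski, Homogenization of the Schr\"odinger equation and effective mass theorems, \emph{Comm. Math. Phys.} 258 (2005).

\bibitem{CD} E. Cherkaev, B. Davies, S. Guenneau, C. Thalhammer and N. Wellander, High-frequency spectral asymptotics and homogenization for quasiperiodic operators, arXiv:2607.03064.

\bibitem{D} A. Dietlein, Full Szeg\H{o}-type trace asymptotics for ergodic operators on large boxes, \emph{Comm. Math. Phys.} 362 (2018).

\bibitem{DG} J. J. Duistermaat and V. W. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} 29 (1975).

\bibitem{FL} R. L. Frank and S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, \emph{Invent. Math.} 241 (2025).

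\bibitem{GL} P. G\'erard and \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993).

\bibitem{GMMP} P. G\'erard, P. A. Markowich, N. J. Mauser and F. Poupaud, Homogenization limits and Wigner transforms, \emph{Comm. Pure Appl. Math.} 50 (1997).

\bibitem{GM} D. G\'erard-Varet and N. Masmoudi, Homogenization and boundary layers, \emph{Acta Math.} 209 (2012).

\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{I} V. Ya. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, \emph{Funct. Anal. Appl.} 14 (1980).

\bibitem{KLS} C. E. Kenig, F. Lin and Z. Shen, Estimates of eigenvalues and eigenfunctions in periodic homogenization, \emph{J. Eur. Math. Soc.} 15 (2013).

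\bibitem{Ku} P. Kuchment, An overview of periodic elliptic operators, \emph{Bull. Amer. Math. Soc.} 53 (2016).

\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).

\bibitem{MV} S. Moskow and M. Vogelius, First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997).

\bibitem{PS} V. Petkov and L. Stojanov, On the number of periodic reflecting rays in generic domains, \emph{Ergodic Theory Dynam. Systems} 8 (1988).

\bibitem{P} C. Prange, First-order expansion for the Dirichlet eigenvalues of an elliptic system with oscillating coefficients, arXiv:1111.2517.

\bibitem{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution of eigenvalues of partial differential operators}, American Mathematical Society, 1997.

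\bibitem{Se} R. Seeley, An estimate near the boundary for the spectral function of the Laplace operator, \emph{Amer. J. Math.} 102 (1980).

\bibitem{Zh} J. Zhuge, First-order expansions for eigenvalues and eigenfunctions in periodic homogenization, arXiv:1804.10739.

\end{thebibliography}

\end{document}
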